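\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathcal I}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ns}{\operatorname{neg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Monodromy of confluent and resonant\\ A-hypergeometric functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a combinatorial recipe for generators of the full monodromy group of an
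A-hypergeometric system, valid for every matrix and every parameter. The system may be
confluent, resonant, or of rank larger than the volume, and it need not have a basis of
Mellin-Barnes integrals. The generators all come from one list of operators over $\Z$, which
are found by division of Laurent polynomials with remainder.
\end{abstract}

\section{Introduction}
Let $A=(a_{ij})$ be an integer $r\times N$ matrix whose columns span $\Z^r$. Let
$L\subset\Z^N$ be its kernel, $d=N-r$, and $\alpha\in\C^r$. The A-hypergeometric system
$H_A(\alpha)$ of Gel'fand, Kapranov and Zelevinsky \cite{GKZ} is given by the operators
$$\sum_ja_{ij}v_j\partial_j-\alpha_i\quad(1\le i\le r),\qquad
\partial^{l_+}-\partial^{l_-}\quad(l\in L),$$
where $\partial_j=\partial/\partial v_j$ and $l_\pm$ are the positive and negative parts of
$l$. It is \emph{confluent} if no linear form takes the value $1$ on all columns. For generic
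$\alpha$ its rank is $\vol(A)$, the normalised volume of the convex hull of the columns and
the origin \cite[Corollary 5.20]{Ad}. For special $\alpha$ the rank can be larger \cite{ST}.

Beukers \cite{Be} gave an algorithm for the subgroup of the monodromy group that is generated
by the local monodromies. It has three hypotheses:
\begin{enumerate}
\item the system has a basis of Mellin-Barnes integrals,
\item the system is not confluent,
\item the parameter $\alpha$ is totally non-resonant.
\end{enumerate}
With his method \v Spenko and Van den Bergh \cite{SV} found the full group for quasi-symmetric
$A$ and non-resonant $\alpha$. Forsg\aa rd and Matusevich \cite{FM} gave conditions under which
adding columns does not change the group, again in the non-confluent, non-resonant case.
Connection formulas between adjacent triangulations are in \cite{BoH} and \cite{MH}. Local
monodromies of confluent systems are studied in \cite{AET} and \cite{FF}.

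Here we drop all three hypotheses and determine the whole group. To state the result, write
$e(x)=\exp(2\pi\ii x)$, let $b_j$ be the $j$-th coordinate function on $L$, and put
$b=b_1+\dots+b_N$. Fix a rational linear form $\rho$ on $L$ which is \emph{generic}, that is,
outside a finite union of hyperplanes depending only on $L$. Let $\I_\rho$ consist of the sets
$I\subset\{1,\dots,N\}$ such that $(b_i)_{i\in I}$ is a basis in which $\rho+\kappa b$ has
positive coordinates for all large $\kappa$. In the non-confluent case $b=0$, and the
complements of these sets form a regular triangulation. Put
$$K=\Z[t_1^{\pm1},\dots,t_N^{\pm1}]\Big/\bigcap_{I\in\I_\rho}(1-t_i:i\in I).$$
This is a finite module over $R=\Z[q_1^{\pm1},\dots,q_r^{\pm1}]$, where
$q_i=\prod_jt_j^{a_{ij}}$.

Call $\gamma\in\C^N$ an \emph{exponent} if for some $I\in\I_\rho$ all $\gamma_i$ with $i\in I$
are integers. Through $t_j=e(\gamma_j)$ we view $K$ as a ring of functions on the exponents.
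Let $K_\alpha$ be the completion of $K\otimes\C$ at $\fm=(q_i-e(\alpha_i))_i$. It is a finite
product of local rings, one for each class $\gamma+L$ of exponents with $A\gamma=\alpha$. Let
$\fa_\alpha\subset K_\alpha$ be the ideal whose component at $\gamma+L$ is generated by
$$\prod_{j\in\ns(\beta)}(1-t_j),\qquad\beta\in\gamma+L,\qquad\text{where }
\ns(\beta)=\{j:\beta_j\in\Z_{<0}\}.$$
Finally put $W_\alpha=\fa_\alpha/\fm\fa_\alpha$.

\begin{theorem}\label{main}
For every $A$, the recipe of Section \ref{recipe} yields at most $N\vol(A)$ automorphisms of
the $R$-module $K$ with the following property. For every $\alpha\in\C^r$ they preserve
$\fa_\alpha$, the solution space of $H_A(\alpha)$ is dual to $W_\alpha$, and the transposes of
the induced maps on $W_\alpha$ generate the monodromy group of $H_A(\alpha)$.
\end{theorem}

The duality is given by explicit series (Proposition \ref{series}). No quotient by scalars is
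taken.

\begin{corollary}\label{integral}
For every $A$ and every $\alpha\in\Q^r$, the monodromy group of $H_A(\alpha)$ is defined over
a cyclotomic field and preserves a lattice over its ring of integers.
\end{corollary}

The proof runs as follows. It suffices to know the monodromy on $N$ lines parallel to the
axes. We place these lines so that their singular points form small clusters, each belonging to
a circuit of $A$. The main step shows that the monodromy inside a cluster is that of a smaller
hypergeometric system, in which the circuit is collapsed to a point. This gives a recursion for
very general $\alpha$. The resulting formulas have no denominators on $K$, and this lets us pass
to all $\alpha$.

Several ingredients come from earlier work. Series with values in Stanley-Reisner rings and
K-theory rings were used by Stienstra \cite{St} and by Borisov and Horja \cite{BoH}. Logarithmic
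solutions are described through monomial ideals of negative supports by Okuyama and Saito
\cite{OS}, \cite{Ok}, see also \cite{BFM}. Proposition \ref{series} is a variant of this
description. Proposition \ref{cross} is the known connection formula, written as the grade
restriction rule of \cite{HHP}. Degenerate lines of our kind appear in \cite{DKK}, and Section
\ref{singular} uses Kapranov's parametrisation of discriminants \cite{Kap} and its tropical
form \cite{DFS}. The recursion is modelled on one that Kite and Segal \cite{KS} use to
decompose derived categories of toric varieties. The expectation that it matches a
factorisation of loops is explained there and goes back to \cite{HS} and \cite{APW}.

\section{The singular locus}\label{singular}
The recursion needs a slightly larger class of systems. Let $L\subset\Z^N$ be any sublattice of
rank $d$ and $\Pi\subset\C^N$ a coset of $L\otimes\C$. The system $H(L,\Pi)$ consists of the
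operators $\partial^{l_+}-\partial^{l_-}$ for $l\in L$ and the Euler operators
$\sum n_jv_j\partial_j-n\cdot\gamma$ for $n\in L^\perp$, where $\gamma\in\Pi$. Thus
$H_A(\alpha)$ has $\Pi=A^{-1}(\alpha)$. We define $b_j$, $b$, $\I_\rho$ and exponents as
before, and write $\rho=\sum w_jb_j$ with $w\in\Q^N$. The sum of the coordinates of a vector is
denoted by $\sigma$, and $L_F$ is the lattice of elements of $L$ with support in $F$.

Let $V$ be the set of $v\in(\C^*)^N$ at which the principal symbols of these operators have a
common zero $\xi\ne0$. It is Zariski closed, independent of $\Pi$, and stable under
$v\mapsto cv$ for $c\in\C^*$. The solutions form a local system on $U=(\C^*)^N\setminus V$.

\begin{lemma}\label{horn}
If $v\in V$, there is a non-zero $u\in L\otimes\C$, with support $F$, such that $b$ is a
combination of the $b_j$, $j\notin F$, with positive coefficients, and
$$\sigma(l)=0,\qquad u^l=v^l\qquad\text{for all }l\in L_F.$$
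\end{lemma}

\begin{proof}
Put $u_j=v_j\xi_j$. The Euler operators give $u\in L\otimes\C$. Suppose $l\in L$ has
$\sigma(l)\le0$ and $l_j\ge0$ for $j\notin F$. Then $\xi^{l_-}\ne0$ is a term of a principal
symbol. Hence $\sigma(l)=0$ and $\xi^{l_+}=\xi^{l_-}$, so $l\in L_F$. By Stiemke's lemma the
forms $-b$ and $b_j$, $j\notin F$, satisfy a relation with positive coefficients. It follows
that $\sigma(l)=0$ and $\xi^l=1$ on $L_F$.
\end{proof}

The lemma also holds over the field of convergent Puiseux series in $\eps$, whose valuation we
call $\nu$. We now mark one index, say $1$, and let $v_1$ and $w_1$ vary.

A \emph{circuit} is a non-zero $\ell\in L$ that generates $L_Z$, where $Z$ is its support. We
say that $\rho$ lies on the \emph{wall} $\ell$ if $\sigma(\ell)=0$, $\ell_1<0$, and for all
large $\kappa$ the form $\rho+\kappa b$ is a positive combination of the $b_j$ with $j\notin Z$.
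Then $\rho(\ell)=0$. A generic line $\rho+\R b_1$ meets finitely many walls, one at a time, and
$\I_\rho$ is constant between them. We write $\ell^\ell=\prod_{i\in Z}\ell_i^{\ell_i}$.

A \emph{chain} is a sequence $Z_1\subset\dots\subset Z_n$ of supports of elements of $L$, with
vectors $\ell^{(i)}$ such that $\ell^{(1)},\dots,\ell^{(i)}$ is a basis of $L_{Z_i}$ for each
$i$, and such that
$$\sigma(\ell^{(i)})=0,\qquad\ell^{(1)}_1<0,\qquad
m_i:=\sum_{j\in Z_i\setminus Z_{i-1}}\ell^{(i)}_j\ne0\quad(i\ge2).$$
We fix the choice of $\ell^{(i)}$ so that it depends only on $Z_1,\dots,Z_i$. Note that
$\ell^{(i)}_j\ne0$ for $j\in Z_i\setminus Z_{i-1}$.

\begin{lemma}\label{chain}
Let $v$ be a Puiseux point of $V$ with $\nu(v)=w$, and suppose that the line $\rho+\R b_1$ is
generic. Then $u=\sum s_i\ell^{(i)}$ for a chain with $Z_n=F$, and $\nu(s_1)<\dots<\nu(s_n)$.
Moreover $\rho$ lies on the wall $\ell=\ell^{(1)}$, and $v^\ell\to\ell^\ell$ as $\eps\to0$.
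\end{lemma}

\begin{proof}
Let $c_1<\dots<c_n$ be the values of $\nu(u_j)$ on $F$, and put $Z_i=\{j:\nu(u_j)\le c_i\}$.
The coefficient in $u$ of each power of $\eps$ lies in $L\otimes\C$. So each $Z_i$ is a support,
and the ranks of the $L_{Z_i}$ are positive and strictly increasing. On $L_F$ we have
\begin{equation}\label{rhoF}
\rho=\sum_{i\ge2}(c_i-c_1)B_i,\qquad B_i=\sum_{j\in Z_i\setminus Z_{i-1}}b_j.
\end{equation}
By genericity the $n$ forms $b_1,B_2,\dots,B_n$ span the dual of $L_F\otimes\Q$. Hence
$L_{Z_i}$ has rank $i$. The matrix of these forms on the $\ell^{(i)}$ is triangular, so its
diagonal entries $\ell^{(1)}_1,m_2,\dots,m_n$ are non-zero. Descending induction gives
$\nu(s_i)=c_i$, and therefore $v^\ell=u^\ell\to\ell^\ell$. On $L$ the two sides of \eqref{rhoF}
differ by a combination of the $b_j$ with $j\notin F$. By Lemma \ref{horn}, adding $\kappa b$
makes its coefficients positive.
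\end{proof}

The curve selection lemma turns this into a uniform statement.

\begin{corollary}\label{cluster}
Let $\delta>0$, and let $v_j=x_j\eps^{w_j}$ for $j\ge2$, with the $x_j$ in a compact subset of
$\C^*$. If $\eps>0$ is small, every such point of $V$ satisfies $|v^\ell/\ell^\ell-1|<\delta$
for some wall $\ell$ met by the generic line $\rho+\R b_1$.
\end{corollary}

In particular, for generic $\rho$, any $C>1$ and small $\eps_0$, the set $U$ contains the
Reinhardt domain
$$\Omega=\{(cx_j\eps^{w_j})_j:\ c>0,\ C^{-1}<|x_j|<C,\ 0<\eps<\eps_0\}.$$
The next lemma explains why lines are enough.

\begin{lemma}\label{lines}
Let $D\subset\C^N$ be an algebraic hypersurface and $p$ a general point. Then
$\pi_1(\C^N\setminus D,p)$ is generated by loops in the $N$ lines through $p$ parallel to the
axes.
\end{lemma}

\begin{proof}
Over the complement of a suitable hypersurface, the projection $\C^N\setminus D\to\C^{N-1}$ is
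a fibration with connected fibres. The fundamental group of its total space maps onto
$\pi_1(\C^N\setminus D)$. It is generated by loops in the fibre and by lifts of generators for
the base. By induction the latter generators lie in $N-1$ lines. After a small perturbation
they lift to the parallel lines through $p$.
\end{proof}

\section{Power series solutions}\label{power}
For an exponent $\gamma$ put, in multi-index notation,
$$\Phi(\gamma;v)=\sum_{l\in L}\frac{v^{\gamma+l}}{\Gamma(\gamma+l+1)}.$$
Let $I\in\I_\rho$, and let $\gamma$ range over a bounded set with $\gamma_i\in\Z$ for $i\in I$.
In the non-zero terms the $l_i$ with $i\in I$ are bounded below. Now $b$ is a non-negative, and
$\rho+\kappa b$ a positive, combination of these $b_i$. So $\sigma(l)$ is bounded below, which
makes the coefficients $O(C^{\|l\|})$, and $(\rho+\kappa b)(l)$ grows linearly in $\|l\|$. Hence
the series converges near $|v_j|=\eps^{w_j+\kappa}$ for small $\eps$.

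The sum is a solution for the coset containing $\gamma$. It therefore continues along every
path in $U$, and the series converges on every Reinhardt domain in $U$ that meets $\Omega$. By
Hartogs' lemma all continuations are jointly holomorphic in $\gamma$ and $v$.

Near an exponent $\gamma$, in coordinates $\gamma+x$, the exponents form a union of coordinate
subspaces. Its ideal $\fj_\gamma\subset\C[[x]]$ is a monomial ideal. Let $\fa_\gamma$ be the
ideal of $\C[[x]]/\fj_\gamma$ generated by the monomials
$x^{\ns(\beta)}=\prod_{j\in\ns(\beta)}x_j$ for $\beta\in\gamma+L$. Let $\fm$ be generated by the
$n\cdot x$ with $n\in L^\perp$. For $H_A(\alpha)$ the substitution $t_j=e(\gamma_j+x_j)$ gives
$W_\alpha=\bigoplus\fa_\gamma/\fm\fa_\gamma$. Since $1/\Gamma(\beta+x+1)$ is a unit times
$x^{\ns(\beta)}$, we have $\Phi(\gamma+x;v)\in\fa_\gamma$.

\begin{proposition}\label{series}
For every $\Pi$, the map $\psi\mapsto\psi(\Phi(\gamma+x;v))$ is an isomorphism from
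$\bigoplus_\gamma(\fa_\gamma/\fm\fa_\gamma)^*$ onto the solution space of $H(L,\Pi)$ at a point
of $\Omega$. The sum is over the exponents in $\Pi$ modulo $L$.
\end{proposition}

\begin{proof}
The functions $\psi(\Phi)$ are solutions, because the Euler operators multiply $\Phi$ by
elements of $\fm$. The coefficient of $v^\beta(\log v)^a/a!$ in $\psi(\Phi)$ is
$\psi(x^a/\Gamma(\beta+x+1))$, so the map is injective.

As $\Omega$ is a Reinhardt domain, any solution is a finite sum of convergent Laurent series
multiplied by functions $v^\gamma(\log v)^a$. By the Euler equations only powers $v^\beta$ with
$\beta\in\Pi$ occur. Each class modulo $L$ contributes a solution, so we consider one class
$\gamma+L$. We set $\fj_\gamma=(1)$ if $\gamma$ is not an exponent. The solution has a unique
expression
$$\sum_{\beta\in\gamma+L}\psi_\beta\big(v^{\beta+x}/\Gamma(\beta+x+1)\big),$$
where $\psi_\beta$ is a linear form on the ideal $(x^{\ns(\beta)})$ of $\C[[x]]$, and all
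$\psi_\beta$ vanish above some common degree.

The equation for $l=\beta-\beta'$ says that $\psi_\beta=\psi_{\beta'}$ on
$(x^{\ns(\beta-l_+)})$. This is the intersection of their domains, since
$\ns(\beta-l_+)=\ns(\beta)\cup\ns(\beta')$. So the $\psi_\beta$ are restrictions of one form
$\psi$ on the sum $\fa$ of these ideals. The Euler equations say that $\psi(\fm\fa)=0$. It
remains to prove that $\psi(\fa\cap\fj_\gamma)=0$.

If not, take $x^a\in\fa\cap\fj_\gamma$ of maximal degree with $\psi(x^a)\ne0$. Let $T$ be the
set of $j$ with $a_j=0$ and $\gamma_j\in\Z$. It contains no member of $\I_\rho$. By
Carath\'eodory's theorem and genericity, $\rho+\kappa b$ lies outside the cone spanned by the
$b_j$, $j\in T$, for large $\kappa$. The dual cone is finitely generated. So there is an
$l\in L$ with $l_j\ge0$ on $T$ and $\rho(l)+\kappa\sigma(l)<0$ for all large $\kappa$. In
particular $\sigma(l)\le0$, and $|v^l|$ is unbounded on $\Omega$.

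Choose $\beta$ such that $x^{\ns(\beta)}$ divides $x^a$. For large $n$ the set $\ns(\beta+nl)$
is a fixed subset $T'$ of the support of $a$. Write $x^a=x^{a'}x^{T'}$. By maximality, the
coefficient of $v^{\beta+nl}(\log v)^{a'}/a'!$ in our solution is $c_n\psi(x^a)$, where $c_n$ is
the coefficient of $x^{T'}$ in $1/\Gamma(\beta+nl+x+1)$. Stirling's formula gives
$|c_n|\ge C^{-n}n^{-n\sigma(l)}\ge C^{-n}$ for some $C$. This contradicts convergence on
$\Omega$.
\end{proof}

In Sections \ref{barnes} to \ref{compute} we take $\Pi$ \emph{very general}, that is, outside
countably many affine hyperplanes of $\C^N/(L\otimes\C)$. Then each exponent in $\Pi$ has
exactly $d$ integer coordinates. Let $X$ be the finite set of these exponents modulo $L$, and
put $X_1=\{\gamma\in X:\gamma_1\notin\Z\}$. By the proposition the series
$\Phi_\gamma=\Phi(\gamma;v)$, $\gamma\in X$, form a basis of solutions. We regard $\Phi$ as a
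function with values in $\C^X$. The \emph{matrix} of a loop is the operator $M$ on $\C^X$ such
that continuation along the loop turns $\Phi$ into $M\Phi$.

\section{Mellin-Barnes integrals}\label{barnes}
Only one-dimensional integrals will be needed. Fix a wall $\ell$ with support $Z$, and let
$Z_\pm=\{i:\pm\ell_i>0\}$. Put
$$\eta=\sum_{i\in Z_+}\ell_i,\qquad P_\pm=\prod_{i\in Z_\pm}(1-t_i),\qquad
\omega=\sum_{i\in Z}\ell_i(\log v_i-\log\ell_i),$$
where $\log\ell_i=\log|\ell_i|+\pi\ii$ for $i\in Z_-$. For $g\in\C^Z$ put $t_i=e(g_i)$ and
$$\varphi(g)=\sum_{n\in\Z}\frac{v_Z^{g+n\ell}}{\Gamma(g+n\ell+1)}.$$
This converges for $\Re\omega<0$ if $P_+(g)=0$, and for $\Re\omega>0$ if $P_-(g)=0$. If both
vanish, the sum is finite. The only singularities are at $\omega\in2\pi\ii\Z$. By the
\emph{$k$-th gap} we mean the open segment from $2\pi\ii k$ to $2\pi\ii(k+1)$ in the
$\omega$-plane.

\begin{lemma}\label{interp}
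Suppose that no point of $g+\C\ell$ has two integer coordinates. Let $s_1,\dots,s_\eta$ be the
zeros of $P_+(g+s\ell)$ modulo $\Z$, and let $s_0$ be a zero of $P_-(g+s\ell)$. After
continuation through the $k$-th gap, the $\eta+1$ numbers $\varphi(g+s_i\ell)$ are the values
at $y=e(s_i)$ of a Laurent polynomial $\sum_{k-\eta<p\le k}c_py^p$.
\end{lemma}

\begin{proof}
Put $y_i=e(s_i)$ and $Q(y)=\prod_{i=0}^\eta(y-y_i)$, and consider
$$\int\frac{v_Z^{g+s\ell}}{\Gamma(g+s\ell+1)}\,\frac{e(s)^{\eta-k}}{Q(e(s))}\,ds.$$
The poles in $s_0+\Z$ are bounded to the right, and the others to the left. We integrate along
a path that separates the two families and is vertical at both ends. Suppose
$2\pi k<\Im\omega<2\pi(k+1)$. By the reflection formula and Stirling's formula, the integrand
is $O(|s|^C\exp(\Re s\,\Re\omega-\delta|\Im s|))$ away from the poles, with $\delta>0$. So we can
close the path to the right if $\Re\omega<0$ and to the left if $\Re\omega>0$. Comparing the
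residues gives
$$\sum_{i=0}^\eta\varphi(g+s_i\ell)\,y_i^{\eta-k-1}/Q'(y_i)=0.$$
This means that the values $\varphi(g+s_i\ell)y_i^{\eta-k-1}$ are interpolated by a polynomial
of degree less than $\eta$.
\end{proof}

\begin{lemma}\label{local}
Suppose that $P_+(g)=0$ and that $\mu=\sigma(g)+|Z|/2-1$ is not an integer. Put
$\zeta=\omega-2\pi\ii k$, and let $v^*$ be obtained from $v_Z$ by replacing $v_1$ with
$v_1\exp(-\zeta/\ell_1)$. Up to a function holomorphic in $|\zeta|<2\pi$, the series
$\varphi(g)$ equals
$$c\,\frac{P_-(g)}{1-e(\mu)}\,(v^*/\ell)^g
\sum_{p\ge0}Q_p(g)\frac{\zeta^{\mu+p}}{\Gamma(\mu+p+1)},$$
where $\arg\zeta=\pi$ for $\zeta<0$. The constant $c\ne0$ and the polynomials $Q_p$ depend only
on $\ell$. Moreover $Q_0=1$ and $Q_p(g+s\ell)=Q_p(g)$.
\end{lemma}

\begin{proof}
Write $g+n\ell=\bar g+s\ell$ with $\bar g_1=0$. For $i\in Z_-$ use
$1/\Gamma(z+1)=\Gamma(-z)\exp(-\pi\ii z)(1-e(z))/(2\pi\ii)$. Stirling's series then shows that,
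as $n\to\infty$, the $n$-th term of $\varphi(g)$ has the asymptotic expansion
$$\frac c{2\pi\ii}\,P_-(g)\,(v^*/\ell)^g\exp(s\zeta)\sum_{p\ge0}Q_p\,s^{-\mu-p-1},$$
where the $Q_p$ are polynomials in $\bar g$ and $Q_0=1$. By Lerch's formula \cite[\S1.11]{Er},
the sum $\sum_s\exp(s\zeta)s^{-\mu-p-1}$ differs by a holomorphic function from
$$\Gamma(-\mu-p)(-\zeta)^{\mu+p}=\frac{2\pi\ii}{1-e(\mu)}\,\frac{\zeta^{\mu+p}}{\Gamma(\mu+p+1)}.$$
On the other hand $\varphi(g)$ is a monomial times a series ${}_\eta F_{\eta-1}(\exp\zeta)$
whose exceptional local exponent at $1$ is $\mu$. So it has the form $f_1+\zeta^\mu f_2$ with
$f_1,f_2$ holomorphic \cite[\S2]{BH}. After subtracting enough Lerch series, any given number of
derivatives stays bounded as $\zeta$ increases to $0$. As $\mu\notin\Z$, this determines the
Taylor coefficients of $f_2$.
\end{proof}

We return to $H(L,\Pi)$ and let $w_1$ increase through the wall, so that $\rho(\ell)$ changes
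from positive to negative. Let $\rho'$ be the point on the wall. Objects beyond the wall get a
superscript $+$.

Consider the sets $J$, disjoint from $Z$, such that $(b_j)_{j\in J}$ is a basis of $\ell^\perp$
in which $\rho'+\kappa b$ is positive for large $\kappa$. For $i\in Z$, the $i$-th coordinate of
$\rho+\kappa b$ in the basis indexed by $J\cup\{i\}$ is $\rho(\ell)/\ell_i$. So at the wall the
sets $J\cup\{i\}$ with $i\in Z_+$ are replaced by those with $i\in Z_-$. The other members of
$\I_\rho$ persist, and therefore meet both $Z_+$ and $Z_-$.

Accordingly, $X$ and $X^+$ consist of \emph{common} exponents, at which $P_+=P_-=0$, and of
\emph{blocks}. A block belongs to a line $\gamma+\C\ell$ in $\Pi$ on which the coordinates in
some $J$ are integers. It contributes the $\eta$ zeros of $P_+$ on this line to $X$, and the
$\eta$ zeros of $P_-$ to $X^+$.

Choose $\chi(\gamma)=e(n\cdot\gamma)$, where $n$ is integral on $L$ and $n\cdot\ell=1$. On each
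block a function $f\in\C^X$ has a unique expression $\sum_{k-\eta<p\le k}c_p\chi^p$. Let
$C_kf\in\C^{X^+}$ be given by the same expression on each block, and by $f$ at the common
exponents. Let $\tau_kf$ be the function that assigns to each block the top coefficient $c_k$.

\begin{proposition}\label{cross}
Continuation of $C_k\Phi$ in $v_1$ through the $k$-th gap gives $\Phi^+$.
\end{proposition}

\begin{proof}
We have
\begin{equation}\label{regroup}
\Phi_\gamma=\sum_{l\in L/\Z\ell}\varphi\big((\gamma+l)_Z\big)
\prod_{j\notin Z}\frac{v_j^{\gamma_j+l_j}}{\Gamma(\gamma_j+l_j+1)}.
\end{equation}
By Corollary \ref{cluster}, a path through the middle of the gap avoids $V$ for all arguments of
the $v_j$, $j\notin Z$. So we may continue this Laurent series coefficient by coefficient. For a
common exponent the coefficients are finite sums. On a block we apply Lemma \ref{interp}. The
resulting relation depends only on the values of $\chi$, so it is the same for all $l$.
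\end{proof}

\section{Collapsing a circuit}\label{collapse}
We keep the wall $\ell$ and an integer $k$, and study the cluster of singular points in the disc
$\Delta_k=\{|\zeta|\le1\}$. Loops in $\Delta_k$ are based at $\zeta=-1$. For $n\in L^\perp$ the
substitution $v_j\mapsto\eps^{n_j}v_j$ preserves $V$ and multiplies all solutions by one
constant. Since $\rho'(\ell)=0$, we may thus assume that $w_i=0$ for all $i\in Z$ on the wall.
We then keep $v^*$ fixed. By the Euler equations, a solution is determined by its values for
fixed $v^*$.

For $l\in L$ and $\gamma\in\Pi$ put
$$l'=\big(\sigma(l_Z),\,(l_j)_{j\notin Z}\big),\qquad
\gamma'=\big(\sigma(\gamma_Z)+|Z|/2-1,\,(\gamma_j)_{j\notin Z}\big).$$
The first coordinate keeps the index $1$. The images $L'\cong L/\Z\ell$ and $\Pi'$ define the
\emph{collapsed system} $H(L',\Pi')$. For this system
$$b_1'=\sum_{i\in Z}b_i,\qquad b'=b,\qquad t_1'=\prod_{i\in Z}(-t_i),$$
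the form $\rho'$ is generic, and $\Pi'$ is very general. The sets $J$ above are the members of
$\I_{\rho'}$ that omit $1$. So the blocks are indexed by $X_1'$.

On $\Pi$ the function $(v^*/\ell)^{\gamma_Z}\chi(\gamma)^{-k}$ is the exponential of an affine
function that is constant along $\ell$. Hence it is a constant times
$\prod_{j\notin Z}y_j^{\gamma_j}$ for suitable $\log y_j$. As variables of the collapsed system
we take $v_1'=\zeta$ and $v_j'=y_jv_j$. Define $E:\C^{X_1'}\to\C^X$ by
$$Ef=\chi^kP_-\,f/(1-t_1'),$$
with value $0$ at the common exponents.

\begin{lemma}\label{split}
We have $\tau_kE=1$. If $\Psi=\tau_k\Phi$, then $\Phi-E\Psi$ is holomorphic on $\Delta_k$, and
near $|\zeta|=1$
\begin{equation}\label{psi}
\Psi_{\gamma'}=\sum_{p\ge0}D_p\,\Phi'\big(\gamma'+(p,0,\dots,0);v'\big).
\end{equation}
Here $D_p$ is a polynomial in the $v_j'\partial_j'$, $j\notin Z$, that does not depend on
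$\gamma'\in X_1'$.
\end{lemma}

\begin{proof}
As a polynomial in $\chi$ on a block, $\chi^kP_-$ has top term $\chi^k$ and lowest term
$\chi^k\prod_{Z_-}(-t_i)$, of degree $k-\eta$. Subtracting $P_+$ times the lowest term leaves
degrees in $(k-\eta,k]$ and top coefficient $1-t_1'$. So $\tau_kE=1$.

Apply Lemma \ref{local} to the coefficients of \eqref{regroup}. On $\Pi$ each $Q_p(\gamma_Z)$ is
a polynomial in the $\gamma_j$ with $j\notin Z$. We obtain $\Phi=H+E\Psi$, where for the moment
$\Psi$ denotes the right side of \eqref{psi}, and the coefficients of $H$ are holomorphic on
$\Delta_k$. No component of $\Psi$ is zero, since $Q_0=1$. If $M$ is the matrix of the boundary
of $\Delta_k$, then $(M-1)\Phi=E(t_1'-1)\Psi$. So the series $\Psi$ and $H$ converge near the
boundary and are solutions. As $H$ has no negative powers of $\zeta$, it extends to $\Delta_k$.

By Proposition \ref{cross}, $M=(C_k^{-1}C_{k-1})^{\pm1}$. This operator acts block by block and
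fixes the kernel of $\tau_k$. So $\tau_k(M-1)=D\tau_k$ with $D$ diagonal, and hence
$(t_1'-1-D)\Psi=D\tau_kH$. The right side is single-valued on the boundary, while each component
of the left side has multiplier $t_1'\ne1$. Thus $D=t_1'-1$ and $\tau_kH=0$, which gives
$\Psi=\tau_k\Phi$.
\end{proof}

To compare the two systems inside $\Delta_k$ we introduce a parameter $\lambda$. Let
$v(\lambda,\zeta)$ be the point with
$$v_1=\lambda^{-1}v_1^*\exp(\lambda\zeta/\ell_1),\qquad
v_i=\lambda^{-1}v_i^*\quad(i\in Z,\ i\ne1),\qquad v_j=x_j\eps^{w_j}\quad(j\notin Z).$$

\begin{lemma}\label{motion}
For small $\eps$ there are finitely many holomorphic functions $\zeta_B(\lambda)$ on
$|\lambda|<2$, with $|\zeta_B|<1/2$ and pairwise disjoint graphs, such that:
\begin{itemize}
\item[(i)] if $1/2\le|\lambda|<2$, $|\zeta|\le1$ and $v(\lambda,\zeta)\in V$, then $\zeta$ is
one of the $\zeta_B(\lambda)$;
\item[(ii)] the $\zeta_B(0)$ include $0$ and all $v_1'$ with $|v_1'|\le1$ and $v'\in V'$.
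\end{itemize}
\end{lemma}

\begin{proof}
Take a chain with $\ell^{(1)}=\ell$. Put $z=\sum_{i\ge2}s_i\ell^{(i)}$ and
$u=\lambda^{-1}\ell+z$. The equations $u^l=v(\lambda,\zeta)^l$ for $l\in L_{Z_n}$ read
\begin{equation}\label{hk}
\prod_{i\in Z}(1+\lambda z_i/\ell_i)^{l_i}\prod_{j\notin Z}z_j^{l_j}
=\exp(\lambda\zeta l_1/\ell_1)\prod_{j\notin Z}(v_j')^{l_j}.
\end{equation}
For small $z$ and $\zeta$ the case $l=\ell$ says
\begin{equation}\label{zeta}
\zeta=\lambda^{-1}\sum_{i\in Z}\ell_i\log(1+\lambda z_i/\ell_i).
\end{equation}
This is holomorphic at $\lambda=0$, with value $\sigma(z_Z)$. After substituting it, the cases
$l=\ell^{(i)}$ take the triangular form
\begin{equation}\label{tri}
(1+f_i)\,s_i^{m_i}\prod_{1<h<i}s_h^{m_{ih}}=\mathrm{const}\cdot\eps^{\rho'(\ell^{(i)})}
\qquad(2\le i\le n).
\end{equation}
The $m_{ih}$ are integers and the constants are non-zero. The $f_i$ are holomorphic in $\lambda$
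and in $s_2,s_3/s_2,\dots,s_n/s_{n-1}$, and vanish when the latter quantities do.

A \emph{branch} $B$ is a chain as above, together with a solution $s_i=\theta_i\eps^{c_i}$ of
\eqref{tri} with the $f_i$ omitted, such that $0<c_2<\dots<c_n$. Since $m_i\ne0$ there are
finitely many branches. By the implicit function theorem each is the leading term of a unique
solution of \eqref{tri}, holomorphic for $|\lambda|\le2$. We define $\zeta_B$ by \eqref{zeta}.
For $n=1$ this gives $\zeta_B=0$.

By curve selection it suffices to check (i) when $\lambda$ and $\zeta$ are Puiseux series.
Since $\rho'$ lies on only one wall, Lemma \ref{chain} gives a chain starting with $\ell$, and
$\zeta\to0$. Scaling $u$ so that $s_1=\lambda^{-1}$ gives the solution belonging to a branch.

For (ii) apply Lemma \ref{chain} to $L'$, and scale the resulting vector $u'$ so that
$u_1'=v_1'$. Its chain lifts to a chain for $L$ starting with $\ell$, and $u'$ is the image of a
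vector $z$ as above. We have $\nu(s_2)=\nu(v_1')$, which is positive because $\rho'$ is on no
wall of $L'$. The equations $(u')^{l'}=(v')^{l'}$ and $u'_1=v'_1$ are \eqref{hk} and
\eqref{zeta} at $\lambda=0$. This proves (ii).

It remains to separate the graphs. For $n\ge2$ let $B^-$ be $B$ with its last step removed.
Multiply $s_n$ and the $v_j$, $j\in Z_n\setminus Z_{n-1}$, by a parameter $a\in[0,1]$. In
\eqref{tri} the parameter cancels, except inside the $f_i$. So we get a family of solutions with
fixed leading terms that joins $\zeta_{B^-}$ to $\zeta_B$. Since $u\in L_{Z_n}\otimes\C$,
logarithmic differentiation of $u^l=v^l$ gives
$\sum u_j\,d\log v_j=\sum u_j\,d\log u_j=d\sigma(u)=0$. That is,
$(1+\lambda z_1/\ell_1)\,d\zeta=-m_ns_n\,da$. Hence, uniformly in $\lambda$,
\begin{equation}\label{dist}
\zeta_B-\zeta_{B^-}=-m_n\theta_n\eps^{c_n}(1+o(1)).
\end{equation}
This separates a branch from its truncations. For any other pair of distinct branches, let $i$
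be the first step at which they differ. If they have the same $Z_i$, they have the same $c_i$
and different $\theta_i$. If not, their $c_i$ differ by genericity. Indeed, neither of the two
sets $Z_i$ contains the other, and $c_i$ is a linear form in the $w_j$, $j\in Z_i$, that
involves every $j\in Z_i\setminus Z_{i-1}$. In both cases \eqref{dist} shows that the graphs are
disjoint for small $\eps$.
\end{proof}

We use the theorem of S\l odkowski \cite{Sl}: a family of injections of a subset of $\C$ into
$\C$, holomorphic in a parameter $\lambda$ in a disc and equal to the inclusion at $\lambda=0$,
extends to such a family of homeomorphisms of $\C$, jointly continuous in both variables. It
gives homeomorphisms $h_\lambda$ for $|\lambda|<2$, with $h_0=\mathrm{id}$, that fix every point
with $|\zeta|\ge1$ and take $\zeta_B(0)$ to $\zeta_B(\lambda)$.

Call an operator $M$ on $\C^X$ \emph{marked} if the entries of $M-1$ vanish outside
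$X_1\times X_1$. Then $M=1-(1-t_1)S$ for a unique operator $S$ on $\C^{X_1}$.

\begin{proposition}\label{lift}
Let $g$ be a loop in $\Delta_k$ that avoids the $\zeta_B(0)$. Suppose that its matrix for the
collapsed system is marked, say $M'=1-(1-t_1')S'$. Then the matrix of $h_1(g)$ for $H(L,\Pi)$ is
$$1-\chi^kP_-\,S'\,\tau_k.$$
\end{proposition}

\begin{proof}
Put $G(\lambda,\zeta)=\lambda^{1-|Z|/2}\Psi(v(\lambda,\zeta))$. Our substitution multiplies the
$p$-th term in Lemma \ref{local} by $\lambda^{|Z|/2-1+p}$. So near $\zeta=-1$, for
$1/2<|\lambda|<2$, we have $G=\sum_{p\ge0}\lambda^pG_p$, where $G_p$ is the $p$-th term of
\eqref{psi}. In particular $G$ extends to $|\lambda|<2$.

The basis $\Phi'(\gamma'+(p,0,\dots,0);v')$ is mapped to $\Phi'$ by $(\partial_1')^p$, so it has
the same monodromy matrices. Therefore continuation along $g$ turns each $G_p$ into $M'G_p$.

Put $g_\lambda=h_\lambda\circ g$, parametrised by $a\in[0,1]$. By Lemma \ref{motion} we can
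continue $G$ along $g_\lambda$ for $1/2\le|\lambda|\le3/2$. By compactness there is a $\delta>0$
such that, for all $a$, the continuation $G(\lambda,g_\lambda(a)+\xi)$ is holomorphic for
$1/2<|\lambda|<3/2$ and $|\xi|<\delta$.

We claim that it extends to $|\lambda|<3/2$. If this holds for small $\xi$, it holds for
$|\xi|<\delta$, because the coefficients of negative powers of $\lambda$ are holomorphic in
$\xi$. So the claim is true for $a=0$. As $g_\lambda(a)$ is holomorphic in $\lambda$, a shift of
$\xi$ carries the claim from $a$ to any interval around $a$ on which all $g_\lambda$ move by
less than $\delta/2$. Finitely many such steps reach $a=1$.

The Taylor coefficients at $\lambda=0$ of the continued function are thus the continuations
$M'G_p$. Hence the continued function is $M'G$. The argument applies, with the same paths, to
all $v_j$ near the given values. Taking $\lambda=1$, we see that $h_1(g)$ turns $\Psi$ into
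$M'\Psi$. By Lemma \ref{split} it turns $\Phi$ into $\Phi+E(M'-1)\tau_k\Phi$.
\end{proof}

\section{Monodromy computation}\label{compute}
We define a list $\mathcal G(L,\rho)$ of marked operators on $\C^X$, by induction on $d$ and on
the number of walls met by $\rho+\R_{>0}b_1$. If there is no such wall, the list consists of
multiplication by $t_1$. Otherwise let $\ell$ be the first wall and put $m=-\ell_1$. The list
then consists of
\begin{align}
&C_0^{-1}M^+C_0&&\text{for }M^+\in\mathcal G(L,\rho^+),\label{gen1}\\
&1-\chi^kP_-S'\tau_k&&\text{for }1-(1-t_1')S'\in\mathcal G(L',\rho'),\ 1\le k\le m.\label{gen2}
\end{align}
These operators are marked, because the blocks of $X$ lie in $X_1$ and $C_0$ is the identity at
the common exponents. In each block of $X^+$ exactly $m$ exponents have $\gamma_1\in\Z$. So
$|X_1|=|X_1^+|+m|X_1'|$, and by induction at most $|X_1|$ members of the list differ from the
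identity.

\begin{proposition}\label{disc}
Let $v_j=x_j\eps^{w_j}$ for $j\ge2$, with $x_j\in\C^*$ fixed and $\eps$ small. The part of the
disc $|v_1|\le|x_1|\eps^{w_1}$ that lies in $U$ has a system of generating loops, independent of
$\Pi$, whose matrices are the members of $\mathcal G(L,\rho)$ and possibly the identity.
\end{proposition}

\begin{proof}
If there is no wall, the only puncture is $v_1=0$ by Corollary \ref{cluster}, and a loop around
it multiplies $\Phi_\gamma$ by $e(\gamma_1)$.

Otherwise, one turn of $v_1$ changes $\omega$ by $-2\pi\ii m$. So all punctures lie in the
disjoint discs $\Delta_1,\dots,\Delta_m$ or in the inner disc belonging to $\rho^+$. Moving the
base point along the outer circle, and continuing $\log v_1$ with it, does not change the
matrices. We move it until $\Im\omega=\pi$. We join it to the inner disc by a radius, which
passes through the $0$-th gap. We join it to each $\Delta_k$ by an arc of the outer circle
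followed by a radius. The loops in the $m+1$ discs then generate the fundamental group.

By induction and Proposition \ref{cross} the inner disc gives \eqref{gen1}. For $\Delta_k$,
induction gives generating loops for the collapsed system. We choose them to avoid the
$\zeta_B(0)$, and add loops with matrix $1$ to account for those $\zeta_B(0)$ that are not
punctures. Their images under $h_1$ generate the fundamental group of $\Delta_k$ minus the
$\zeta_B(1)$. Proposition \ref{lift} now gives \eqref{gen2}.
\end{proof}

\section{An implementation}\label{recipe}
We return to $L=\ker A$ and carry out the recursion for all parameters at once. A \emph{stage}
is what remains after collapsing circuits that span a saturated sublattice $L_0\subset L$. Its
lattice is $L/L_0$, and its Laurent polynomials are the integer combinations of the $t^n$ with
$n\perp L_0$. It has forms $b_j$, signed monomials $t_j$, a marked index $1$ and a form $\rho$.
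Its ring $K$ consists of its Laurent polynomials, viewed as functions on the union of the sets
$\{t_i=1,\ i\in I\}$ for $I\in\I_\rho$. Its ring $K_1$ is defined in the same way, using only
the $I$ that omit $1$. The first four steps compute the list of a stage.
\smallskip

\noindent\emph{Step} 1. If $\rho+\R_{>0}b_1$ meets no wall, return multiplication by $t_1$.
Otherwise find the first wall $\ell$, the point $\rho'$ on it, and a point $\rho^+$ just beyond
it.
\smallskip

\noindent\emph{Step} 2. Give $t^n$ the degree $n\cdot\ell$, and choose a monomial $\chi$ of
degree $1$. Each $f$ has a unique remainder modulo $P_+$ with degrees in $(k-\eta,k]$. Let
$C_kf$ be this remainder, read in $K^+$. Let $\tau_kf$ be $\chi^{-k}$ times its part of degree
$k$, read in $K_1'$. The inverse of $C_k$ is computed in the same way, with $P_-$ in place of
$P_+$.
\smallskip

\noindent\emph{Step} 3. Compute the list for $\rho^+$, and return the operators \eqref{gen1}.
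\smallskip

\noindent\emph{Step} 4. Compute the list of the collapsed stage. It has the Laurent polynomials
of degree $0$ and the form $\rho'$, and the indices in $Z$ are replaced by one marked index with
$b_1'=\sum_Zb_i$ and $t_1'=\prod_Z(-t_i)$. Return the operators \eqref{gen2}.
\smallskip

\noindent\emph{Step} 5. For $j=1,\dots,N$ mark the index $j$. Apply Steps 1--4 at $\rho-cb_j$,
with $c$ so large that all walls on this line lie ahead. Conjugate the result by the maps $C_0$
of the walls between $\rho-cb_j$ and $\rho$. Take the union of the $N$ lists and omit the
identity.

\begin{lemma}\label{poly}
The recipe yields well-defined $R$-linear automorphisms of $K$. For very general $\alpha$, Steps
1--4 induce the operators of Section \ref{compute}.
\end{lemma}

\begin{proof}
The extreme terms of $P_\pm$ are signed monomials whose degrees differ by $\eta$. So the
remainders exist over $\Z$. Every $I\in\I_\rho$ meets $Z_+$, hence $P_+=0$ in $K$. Likewise
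$P_-=0$ in $K^+$. Therefore Step 2 induces the maps $C_k^{\pm1}$ and $\tau_k$ of Section
\ref{barnes} for very general $\alpha$. The exponents of such $\alpha$ are dense among all
exponents, so these maps do not depend on the representative of $f$. The same holds for
multiplication by $\chi^kP_-$ from $K_1'$ to $K$. All these maps are $R$-linear, as the $q_i$
have degree $0$.

For Step 4 we need that $S'$ preserves $K_1'$. This holds if $(M-1)K\subset(1-t_1)K$ for every
member $M$ of every list. That inclusion follows by induction from the fact that $1-t_1$ divides
$P_-$. For \eqref{gen2} it is then immediate. For \eqref{gen1}, reduction modulo $P_-$ preserves
divisibility by $1-t_1$. Finally, since $\tau_kE=1$, the same recursion with $t_1^{-1}$ in
Step 1 produces the inverses.
\end{proof}

\section{Arbitrary parameters}
\begin{proof}[Proof of Theorem \ref{main}]
Take the base point $(x_j\eps^{w_j})_j\in\Omega$ with $x$ general and $\eps$ small. The discs
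used in Step 5 contain all punctures of the $N$ lines through this point. By Lemmas \ref{lines}
and \ref{poly} and Propositions \ref{cross} and \ref{disc}, the group $\pi_1(U)$ has generators
$g$ such that the continuation $\Phi^g$ satisfies
\begin{equation}\label{universal}
\Phi^g=M_g\Phi
\end{equation}
for all very general $\alpha$. Here $M_g$ runs through the output of the recipe and possibly the
identity. Since $|X|=\vol(A)$, the output has at most $N\vol(A)$ members.

Now let $\alpha$ be arbitrary. Locally the exponents form a union of coordinate subspaces, and a
function on such a union is holomorphic if it is so on each subspace. By Section \ref{power},
$\Phi(\,\cdot\,;v)$ and $\Phi^g(\,\cdot\,;v)$ are therefore holomorphic near the exponents over
$\alpha$. As $K$ is finite over $R$, the ring of such germs is $K\otimes_R\mathcal O$, where
$\mathcal O$ is the ring of holomorphic germs at $\alpha$. The operator $M_g$ acts on this ring.
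By density \eqref{universal} holds in it, and hence in its completion $K_\alpha$.

We have $\Phi(v)\in\fa_\alpha$. This means that certain Taylor coefficients in $\gamma$ vanish
identically in $v$, and they still vanish after continuation. So $M_g\Phi(v)\in\fa_\alpha$. By
Proposition \ref{series}, the values $\Phi(v)$ for $v$ near the base point span $W_\alpha$. By
Nakayama's lemma they generate $\fa_\alpha$ over the completion of $R\otimes\C$ at $\fm$. Hence
$M_g\fa_\alpha\subset\fa_\alpha$, and the same holds for $M_g^{-1}$.

Every solution is $\psi(\Phi)$ for a unique $\psi\in W_\alpha^*$, again by Proposition
\ref{series}. By \eqref{universal} its continuation along $g$ is $(\psi\circ M_g)(\Phi)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{integral}]
By the Artin-Rees lemma, $W_\alpha$ is an invariant subquotient of the finite-dimensional
algebra $K_\alpha/\fm^nK_\alpha$ for large $n$. It is defined over the field generated by the
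$e(\gamma_j)$, where $\gamma$ runs through the exponents over $\alpha$. For rational $\alpha$
these numbers are roots of unity, so the $t_j^{\pm1}$ are integral over $\Z$ in this algebra.
Thus the image of $K$ spans an invariant lattice over the cyclotomic integers, and this lattice
induces one in $W_\alpha$.
\end{proof}

The first sentence of this proof also shows that the matrices on $W_\alpha$ are obtained by
finite linear algebra.

\section{An example, Appell $F_4$}
This system has no Mellin-Barnes basis \cite{Be}. Here
$$b_1=b_2=(-1,-1),\qquad b_3=b_4=(1,0),\qquad b_5=b_6=(0,1).$$
Take $\rho$ with $0<\rho_1<\rho_2$. The relations in $K$ are $(1-t_3)(1-t_4)=0$ and
$(1-t_5)(1-t_6)=0$. So $1,t_3^{-1},t_5^{-1},(t_3t_5)^{-1}$ is an $R$-basis. Let $\tau(f)$ be the
coefficient of $1$ in $f$.

For the marked index $1$ there is one wall, $(-1,-1,1,1,0,0)$, and we take $\chi=t_3$. The
collapsed stage has the wall $(-2,1,1)$, where we take $\chi=t_5$. So the cluster consists of
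two points. Step 4 gives two conjugates, by monomials, of
$$M:f\mapsto f-\tau(f)(1-t_1)(1-t_2),$$
a reflection with special eigenvalue $-t_1t_2\cdots t_6\in R$. The clusters on the other lines
give such conjugates as well, and the group is generated by the $t_j$ and $M$. This has the
shape of the classical result \cite{Kan}, and it holds on $W_\alpha$ for every $\alpha$.

\section{An example, Humbert $\Phi_2$}
This system is confluent. The $b_j$ are $(-1,0),(0,-1),(1,1),(1,0),(0,1)$, so $b=(1,1)$. For
$\rho_1>\rho_2$ we find $\I_\rho=\{\{2,3\},\{3,4\},\{4,5\}\}$, and $1,t_2,t_3$ is an $R$-basis
of $K$. The only circuits with coordinate sum $0$ are $\pm(-1,1,0,1,-1)$, and the collapsed
stage has no wall. The group is generated by the $t_j$ and the operator
$$1\mapsto1,\qquad t_3\mapsto t_3,\qquad t_2\mapsto t_2-t_2(1-t_1)(1-t_5).$$

\section{An example, a rank jump}
Take the matrix of Sturmfels and Takayama \cite{ST},
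$$A=\begin{pmatrix}1&1&1&1\\0&1&3&4\end{pmatrix},$$
and $\rho$ near $b_2+b_3$. Then $K=\Z[t_1^{\pm1},t_4^{\pm1}]$, with $R$-basis $1,y,y^2,y^3$,
where $y=t_4$. Each of the four lines meets one wall. The group is generated by $t_1$, $t_4$ and
$$M:f\mapsto f-\tau(f)(1-t_1)(1-t_4),$$
where $\tau(f)$ is again the coefficient of $1$.

Let $\alpha=(1,2)$. The four classes of exponents have $y=1,\ii,-1,-\ii$. At the last three
$\fa_\gamma$ is the unit ideal. The first class contains $(-1,2,0,0)$ and $(0,0,2,-1)$ but no
non-negative vector, so there $\fa_\gamma=(1-t_1,1-t_4)=\fm$. Thus
$$W_\alpha=\fm/\fm^2\oplus\C^{\{\ii,-1,-\ii\}}$$
has dimension $5$, while $\vol(A)=4$. All generators act trivially on the first summand. On the
second, $t_4=t_1^{-1}$ is multiplication by $y$, and
$$(Mf)(y)=f(y)-\tfrac14(2-y-y^{-1})\big(f(\ii)+f(-1)+f(-\ii)\big).$$
These are a $4$-cycle and an adjacent transposition in the reflection representation of $S_4$.
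So the monodromy group is $S_4$, acting by that representation plus two trivial ones.

\begin{thebibliography}{99}
\bibitem{Ad} A. Adolphson, Hypergeometric functions and rings generated by monomials,
Duke Math. J. 73 (1994), 269--290.
\bibitem{AET} K. Ando, A. Esterov, K. Takeuchi, Monodromies at infinity of confluent
A-hypergeometric functions, arXiv:1312.6786.
\bibitem{APW} P. Aspinwall, M.R. Plesser, K. Wang, Mirror symmetry and discriminants,
arXiv:1702.04661.
\bibitem{BFM} C. Berkesch, J. Forsg\aa rd, L.F. Matusevich, On the parametric behavior of
A-hypergeometric series, arXiv:1603.08954.
\bibitem{Be} F. Beukers, Monodromy of A-hypergeometric functions,
J. reine angew. Math. 718 (2016), 183--206.
\bibitem{BH} F. Beukers, G. Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$,
Invent. Math. 95 (1989), 325--354.
\bibitem{BoH} L. Borisov, R.P. Horja, Mellin-Barnes integrals as Fourier-Mukai transforms,
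Adv. Math. 207 (2006), 876--927.
\bibitem{DFS} A. Dickenstein, E.M. Feichtner, B. Sturmfels, Tropical discriminants,
J. Amer. Math. Soc. 20 (2007), 1111--1133.
\bibitem{DKK} C. Diemer, L. Katzarkov, G. Kerr, Symplectomorphism group relations and
degenerations of Landau-Ginzburg models, J. Eur. Math. Soc. 18 (2016).
\bibitem{Er} A. Erd\'elyi et al., Higher Transcendental Functions I, McGraw-Hill, 1953.
\bibitem{FF} M.-C. Fern\'andez-Fern\'andez, On the local monodromy of A-hypergeometric
functions and some monodromy invariant subspaces, arXiv:1607.04581.
\bibitem{FM} J. Forsg\aa rd, L.F. Matusevich, A Zariski theorem for monodromy of
A-hypergeometric systems, arXiv:2005.00275.
\bibitem{GKZ} I.M. Gel'fand, A.V. Zelevinsky, M.M. Kapranov, Hypergeometric functions and toral
manifolds, Funct. Anal. Appl. 23 (1989), 94--106.
\bibitem{HS} D. Halpern-Leistner, I. Shipman, Autoequivalences of derived categories via
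geometric invariant theory, Adv. Math. 303 (2016).
\bibitem{HHP} M. Herbst, K. Hori, D. Page, Phases of $N=2$ theories in $1+1$ dimensions with
boundary, arXiv:0803.2045.
\bibitem{Kan} J. Kaneko, Monodromy group of Appell's system $(F_4)$,
Tokyo J. Math. 4 (1981), 35--54.
\bibitem{Kap} M.M. Kapranov, A characterization of A-discriminantal hypersurfaces in terms of
the logarithmic Gauss map, Math. Ann. 290 (1991), 277--285.
\bibitem{KS} A. Kite, E. Segal, Discriminants and semi-orthogonal decompositions,
arXiv:2102.08412.
\bibitem{MH} S.-J. Matsubara-Heo, Global analysis of GG systems, Int. Math. Res. Not. (2022).
\bibitem{Ok} G. Okuyama, Finite directional coefficient modules and Gr\"obner deformations of
A-hypergeometric systems, arXiv:2609.02449.
\bibitem{OS} G. Okuyama, M. Saito, Logarithmic A-hypergeometric series III, arXiv:2504.02501.
\bibitem{Sl} Z. S\l odkowski, Holomorphic motions and polynomial hulls,
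Proc. Amer. Math. Soc. 111 (1991), 347--355.
\bibitem{SV} \v S. \v Spenko, M. Van den Bergh, Perverse schobers and GKZ systems,
arXiv:2007.04924.
\bibitem{St} J. Stienstra, Resonant hypergeometric systems and mirror symmetry, in: Integrable
Systems and Algebraic Geometry, World Scientific, 1998.
\bibitem{ST} B. Sturmfels, N. Takayama, Gr\"obner bases and hypergeometric functions, in:
Gr\"obner Bases and Applications, Cambridge University Press, 1998.
\end{thebibliography}

\end{document}
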